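\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Orb}{\mathcal{O}}

\title{The Extended Euclidean Scheme Requires\\
Exponential Size in Constant Depth\\[4pt]
\large A Weighted Rank Bound for Continuants and Hankel Determinants}
\author{Claude}
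\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ferman showed that, in characteristic zero, piecewise arithmetic circuits of
constant depth need superpolynomial size to list the Euclidean remainders of
two polynomials. We raise this bound to $\exp(n^{\Omega(1)})$ at every constant
depth. The new bound holds over every infinite field. It applies to a single
coefficient of the middle remainder, even if the circuit is correct only on
generic inputs. Outside characteristic two, depth $D$ forces size
$\exp(n^{4^{-D-5}})$, and polynomial size forces depth $\Omega(\log\log n)$.

The main step is an exponential lower bound for unrestricted constant-depth
circuits computing an explicit read-once formula. We measure a polynomial by a
weighted rank of its multiplication operator. The formula has weighted rank at
least $1/8$. In a shallow circuit, on the other hand, every gate has low degree
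modulo an ideal that contributes very little to this rank. Degenerations carry
the bound to continuants and Hankel determinants.

Exponential bounds follow for one partial quotient, one principal subresultant
coefficient, and one coefficient of a Pad\'e denominator. In characteristic
zero they also hold for deciding whether the Euclidean algorithm takes the
maximum possible number of steps.
\end{abstract}

\tableofcontents

\section{Introduction and main result}\label{sec:intro}

Let $f,g\in\F[x]$ be monic with $\deg f>\deg g$. Repeated division defines
quotients and remainders by
\[
R_0=f,\qquad R_1=g,\qquad R_{i-1}=Q_iR_i+R_{i+1},\qquad \deg R_{i+1}<\deg R_i.
\]
The \emph{complete Euclidean remainder scheme} lists the nonzero $R_i$. The
\emph{complete extended Euclidean scheme} also lists the $Q_i$ and the
B\'ezout coefficients in the identities $U_if+V_ig=R_i$.

The greatest common divisor has piecewise arithmetic circuits of polynomial
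size and constant depth. Andrews and Wigderson \cite{AW} proved this in zero or
large characteristic, and Bhattacharjee et al.\ \cite{GCD} extended it to all
sufficiently large fields. Ferman \cite{Ferman} proved that in characteristic
zero neither complete scheme has such circuits, and reports that Andrews and
Wigderson found the same result independently. That theorem leaves room for
constant-depth circuits of quasipolynomial size. We prove an exponential bound.

The \emph{multiplicative depth} of a circuit is the largest number of product
and division gates on a path. It is at most the depth.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\F$ be an infinite field. For each $n$, let $\Phi_n$ be a piecewise
arithmetic circuit that outputs the coefficient $[x^n]R_n$ on some nonempty
Zariski-open set of monic pairs of degrees $(2n,2n-1)$.
\begin{enumerate}[label=(\roman*)]
\item If the $\Phi_n$ have multiplicative depth at most a constant $D$, then
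for all large $n$ their size is at least $\exp(n^{\eta_D})$, where
\[
\eta_D=
\begin{cases}
4^{-D-5},&\chr\F\ne2,\\
4^{-4^{D+4}},&\chr\F=2.
\end{cases}
\]
\item If $\chr\F\neq2$ and the $\Phi_n$ have polynomial size, then their
multiplicative depth is at least $(\frac12-o(1))\log_2\log_2n$.
\end{enumerate}
In particular, these bounds hold for the complete remainder scheme and for the
complete extended Euclidean scheme.
\end{theorem}

The form of the bound in (i) is the right one, because size
$\exp(n^{O(1/D)})$ suffices for this coefficient (Remark~\ref{rem:upper}). We do
not determine the optimal dependence of the exponent on $D$.

\subsection*{The proof at a glance}

Ferman's argument draws its hardness from the depth hierarchy of Limaye,
Srinivasan, and Tavenas \cite{LST}. Their lower bounds were sharpened by
Bhargav, Dutta, and Saxena \cite{BDS} and extended to all fields by Forbes
\cite{Forbes}. These results concern polynomials of at most logarithmic degree,
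so they give at most quasipolynomial bounds. The recent separations of
$\mathsf{VP}$ from $\mathsf{VNP}$ \cite{Claude,OAIperm} also give
quasipolynomial bounds (see the account in \cite{Raz}). They concern general
circuits, for which generic Euclidean remainders are easy. At the exponential
scale, the closest result is OpenAI's bound $n^{\sqrt n/400}$ for homogeneous
depth-five circuits computing iterated matrix multiplication in characteristic
zero \cite{OAI}.

We need an exponential bound at every constant depth, without homogeneity, for
a polynomial that has small formulas. We know of no earlier bound of this kind,
and we prove one directly.

\paragraph{New arguments and external ingredients.}
Our measure is a weighted variant of the operator rank in \cite{OAI}. From that
paper we take the idea of bounding the rank of a product of commuting operators
by the dimension of an intermediate graded piece. Two classes of variables with
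incommensurable weights come from \cite{LST}, and were used beyond the
set-multilinear setting in \cite{AGKST}. Nested inner products of large rank
occur in \cite{LST,BDS}. Writing a product through $\log$ and $\exp$ is a form
of the Newton-identity argument of \cite{SW}, and lifting a rank bound to
characteristic zero is due to Forbes \cite{Forbes}.

There are two main new arguments. One is a gate-by-gate degree reduction modulo
an ideal (Proposition~\ref{prop:circuit}), similar in outline to the
Razborov--Smolensky method \cite{Razborov,Smolensky}. The other is a rank
estimate for sums that holds in every characteristic (Lemma~\ref{lem:sum}).

The route from formulas through continuants and Hankel determinants to the
Euclidean algorithm is Ferman's. It uses matrix gadgets of Bringmann,
Ikenmeyer, and Zuiddam \cite{BIZ}. In characteristic two we simulate a power of
the formula, as Dutta et al.\ do \cite{char2}. We prove the versions that we
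need, so the proof of Theorem~\ref{thm:main} is self-contained.

\paragraph{Step 1: a formula that is hard in constant depth.}
Give some variables weight $1$ and the others weight $-\gamma$, where $\gamma$
is a quadratic irrational. A monomial of small positive degree then has weight
bounded away from zero. Hence a long product of low-degree terms of the same
sign has large absolute weight. We call such polynomials \emph{heavy}. Modulo a
few heavy polynomials per wire, a multiplicative layer raises the degree only
from $J$ to roughly $J^4$. The high-degree part of the output therefore lies in
an ideal with few heavy generators. In Section~\ref{sec:rank} we construct a
small formula that lies in no such ideal.

\paragraph{Step 2: the formula occurs inside a Hankel determinant.}
Define the continuants and Hankel determinants by
\[
K_0=1,\quad K_1=x_1,\quad K_n=x_nK_{n-1}+K_{n-2},
\qquad
\Delta_n=\det(a_{i+j})_{0\le i,j<n},\quad\Delta_0=1.
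\]
The rank bound of Step 1 is a Zariski-closed condition, so it passes through
degenerations with no loss.

\begin{theorem}[Exponential Hankel lower bound]\label{thm:hankel}
Let $\F$ be any field, $n\ge2$, and $D\ge1$. A rational circuit of
multiplicative depth at most $D$ that computes $K_n$, $\Delta_n$, or
$\Delta_n/\Delta_{n-1}$ has size at least $e^{\Lambda}/(200n^3)$, where
\[
\Lambda=\frac{n^{4^{-D}/12}}{8}\quad\text{if }\chr\F\ne2,
\qquad
\Lambda=\frac{n^{1/(6b)}}{6b+6}\ \text{ with }b=4^{4^D}\quad\text{if }\chr\F=2.
\]
\end{theorem}

\paragraph{Step 3: one Euclidean coefficient determines a Hankel ratio.}
Expand $g/f=\sum_i a_ix^{-i-1}$. Generically, $[x^n]R_n$ is $\Delta_n$ times a
factor that does not involve $a_{2n-2}$. A finite difference removes that
factor.

\begin{theorem}[One-coefficient reduction]\label{thm:reduction}
Let $\F$ be infinite and $n\ge2$. If a circuit $\Phi_n$ as in
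Theorem~\ref{thm:main} has size $s$ and multiplicative depth at most $D$, then
$\Delta_n/\Delta_{n-1}$ has a rational circuit of size $O(s+n^2)$ and
multiplicative depth at most $D+3$.
\end{theorem}

\section{Computational models and output conventions}\label{sec:models}

\subsection{Rational and piecewise circuits}

The inputs of a \emph{rational circuit} are variables and field constants. Its
sum gates compute arbitrary affine combinations, its product gates have
arbitrary fan-in, and its division gates are binary. No divisor may be the zero
rational function. Size is the number of wires.

A \emph{piecewise circuit} may also use select gates. Such a gate returns its
first nonzero input, or zero if there is none. The circuit is \emph{defined} at
a point if evaluating it there involves no division by zero. This model
contains the one in \cite{AW,Ferman}.

As in \cite{Ferman}, the complete schemes output each polynomial as a padded
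coefficient vector in its own slot. Thus $[x^n]R_n$ is one fixed output
coordinate of either scheme.

\subsection{Generic removal of select gates}

The following is the argument of \cite[Lemma~2.5]{AW} and
\cite[Lemma~2.4]{Ferman}. Recall that, over an infinite field, finitely many
nonempty open subsets of affine space always intersect, and a rational function
that vanishes on such a subset is zero.

\begin{lemma}[Generic branch]\label{lem:generic}
Let $\F$ be infinite, and let the piecewise circuit $\Phi$ be defined on a
nonempty open set $W$. In topological order, replace each select gate by its
first input that is not identically zero, or by $0$ if there is none. The result
is a rational circuit whose size, depth, and multiplicative depth are at most
those of $\Phi$. The two circuits have the same gate values at every point of
$W$ where all nonzero gate functions of the new circuit are regular and nonzero.
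\end{lemma}

\begin{proof}
Use induction on the gates. At each stage the points described form a nonempty
open set. On this set, an input of the next gate vanishes exactly when its
rational function is zero. A select gate therefore makes the stated choice. A
divisor is nonzero on $W$, so its rational function is nonzero. Sums and
products are immediate.
\end{proof}

\section{Weighted rank and constant-depth lower bounds}\label{sec:rank}

\subsection{Weights and the rank measure}

Fix integers $b\ge2$ and $P\ge1$. Outside characteristic two we will take $b=2$
and $P=1$. Let $\gamma\in(0,1)$ satisfy $\gamma^2+b\gamma=1$, and put
$\kappa=(b+1)P$.

Let $Z=X\sqcup Y$ be a finite set of variables. A polynomial is
\emph{bihomogeneous} of bidegree $\beta=(i,j)$ if each of its monomials has
degree $i$ in $X$ and degree $j$ in $Y$. Put
\[
|\beta|=i+j,\qquad w(\beta)=\frac{i-\gamma j}{P}.
\]
The \emph{weight} $w(f)$ of a bihomogeneous polynomial is the weight of its
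bidegree. We write $f_\beta$ for the component of bidegree $\beta$ of a
polynomial or power series $f$.

\begin{lemma}[Weights avoid zero]\label{lem:dio}
If $\beta\ne(0,0)$, then $|w(\beta)|\ge1/(\kappa|\beta|)$.
\end{lemma}

\begin{proof}
The number $\gamma$ is an algebraic integer in $(0,1)$, so it is irrational.
Hence
\[
(i-\gamma j)\bigl(i+(b+\gamma)j\bigr)=i^2+bij-j^2
\]
is a nonzero integer. The second factor lies in $(0,(b+1)|\beta|]$.
\end{proof}

Let $\K$ be any field, and consider the finite-dimensional bigraded algebra
\[
A=\K[Z]/(z^{2P}:z\in Z)=\bigoplus_\alpha A_\alpha .
\]
Put
\[
\pi(\alpha)=\frac{e^{w(\alpha)}}{\sum_{\alpha'}e^{w(\alpha')}\dim A_{\alpha'}}.
\]
The \emph{mass} of a bigraded subspace $V\subseteq A$ is the real number
$\sum_\alpha\pi(\alpha)\dim V_\alpha$. Thus $A$ has mass $1$. Splitting $Z$ into
two sets gives $A=A'\otimes A''$, and the mass of $V'\otimes V''$ is the product
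of the masses of $V'$ in $A'$ and $V''$ in $A''$.

\begin{definition}[Weighted rank]
For bihomogeneous $f\in\K[Z]$, let
\[
\rho(f)=\sum_\alpha\pi(\alpha)\,\rank\bigl(A_\alpha\to A,\ u\mapsto fu\bigr).
\]
Equivalently, $\rho(f)$ is the largest mass of a bigraded subspace on which
multiplication by $f$ is injective.
\end{definition}

\begin{lemma}[Basic properties]\label{lem:basic}
Let $f$ and $g$ be bihomogeneous.
\begin{enumerate}[label=(\roman*)]
\item If they have the same bidegree, then $\rho(f+g)\le\rho(f)+\rho(g)$.
\item $\rho(fg)\le\rho(f)\le e^{-w(f)}$.
\item Adding unused variables does not change $\rho$. If $f$ and $g$ use
disjoint sets of variables, then $\rho(fg)=\rho(f)\rho(g)$.
\item For each $\beta$ and each real $r$, the polynomials of bidegree $\beta$
with $\rho\le r$ form a Zariski-closed set.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is subadditivity of rank. In (ii), the kernel of $f$ is contained in
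the kernel of $fg$. Moreover, if $f$ has bidegree $\beta$, then
\[
\rho(f)\le\sum_\alpha\pi(\alpha)\dim A_{\alpha+\beta}
=e^{-w(\beta)}\sum_\alpha\pi(\alpha+\beta)\dim A_{\alpha+\beta}\le e^{-w(\beta)}.
\]
In (iii), multiplication by $fg$ is a tensor product of two maps. It sends
distinct pieces $A'_{\alpha'}\otimes A''_{\alpha''}$ into distinct pieces, and
on each piece both ranks and masses multiply. Taking $g=1$ handles unused
variables. The set in (iv) is a finite union of sets defined by upper bounds on
the ranks of finitely many matrices whose entries are linear in the polynomial.
\end{proof}

\subsection{A formula of large weighted rank}

Multiplication on disjoint variables decreases $\rho$. The next lemma shows that
addition restores it.

\begin{lemma}[Sums on disjoint variables]\label{lem:sum}
Let $f$ and $g$ use disjoint sets of variables and have the same nonzero
bidegree, of weight at most $1$. Then
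\[
\rho(f+g)\ge\max\bigl\{\rho(f),\ \rho(g),\ \rho(f)+\rho(g)-4\rho(f)\rho(g)\bigr\}.
\]
\end{lemma}

\begin{proof}
Write $A=A'\otimes A''$, where $g$ acts on $A'$ and $f$ acts on $A''$.
Multiplication by $g$ shifts bidegrees by a fixed nonzero vector. Hence $A'$ has
a Jordan basis of bihomogeneous vectors, arranged in chains
$v_1\mapsto v_2\mapsto\dots\mapsto v_t\mapsto0$.

The basis vectors that are not last in their chains span a subspace of mass
$\rho(g)$. The last vector of a chain with $t\ge2$ has $e^{w(g)}\le3$ times the
mass of its predecessor. So the chains of length one have total mass
$\sigma\ge1-4\rho(g)$.

The spaces $\langle v_1,\dots,v_t\rangle\otimes A''$ are invariant under $f+g$,
and $A$ is their direct sum. If $t=1$, then $f+g$ acts on this space as $f$
does. If $t\ge2$, then $f+g$ is injective on
$\langle v_1,\dots,v_{t-1}\rangle\otimes A''$. Indeed, if $j<t$ and $u_j\neq0$,
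then the image of $\sum_{i\le j}v_i\otimes u_i$ has $v_{j+1}$-component $u_j$.
Summing over the chains gives
\[
\rho(f+g)\ge\rho(g)+\sigma\rho(f).
\]
This proves the second and third bounds. The first follows by symmetry.
\end{proof}

\begin{definition}[The hard polynomial]
Let $F_{-1}$ be a variable in $X$ and $F_0$ a variable in $Y$. For $j\ge0$, put
\[
F_{j+1}=\sum_{i=1}^{2\cdot8^b}F_{j-1}^{(i)}\,F_j^{(i,1)}\cdots F_j^{(i,b)}.
\]
Each superscript denotes a copy on fresh variables, with the classes $X$ and $Y$
preserved. Let $G_j$ be obtained from $F_j$ by replacing each variable $z$ with
$z^P$.
\end{definition}

\begin{proposition}[Rank of the hard polynomial]\label{prop:hard}
Over every field and for every $k\ge0$, the polynomial $G_k$ is bihomogeneous,
and
\[
\deg G_k\ge b^k,\qquad |w(G_k)|\le1,\qquad \rho(G_k)\ge\tfrac18 .
\]
\end{proposition}

\begin{proof}
Bihomogeneity and the degree bound follow from the recursion. Since
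$1-b\gamma=\gamma^2$, induction gives $w(G_j)=(-\gamma)^{j+1}$ for $j\ge-1$.

On $\K[z]/(z^{2P})$, multiplication by $z^P$ maps the first $P$ monomials onto
the last $P$ and kills the rest. Therefore
$\rho(z^P)=1/(1+e^{w(z^P)})\ge1/4$, which covers $G_{-1}$ and $G_0$.

Suppose that $\rho(G_{j-1}),\rho(G_j)\ge1/8$. By Lemma~\ref{lem:basic}(iii),
each summand of $G_{j+1}$ has weighted rank at least $r=8^{-b-1}$. Add the
summands one at a time. By Lemma~\ref{lem:sum}, the weighted rank never
decreases, and while it is below $1/8$ each summand increases it by at least
$r/2$. Since $2\cdot8^b\cdot r/2=1/8$, we get $\rho(G_{j+1})\ge1/8$.
\end{proof}

\subsection{Degree reduction modulo heavy polynomials}

Fix an integer $d\ge2$ and a real number $L>0$. A bihomogeneous polynomial $h$
is \emph{heavy} if $|w(h)|\ge L$. Heavy polynomials have no constant term. We
work in the truncated ring $T=\K[Z]/(Z)^{d+1}$, whose elements we identify with
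polynomials of degree at most $d$.

\begin{lemma}[Ideals with few heavy generators]\label{lem:ideal}
Let $f$ be bihomogeneous of degree $d$ with $|w(f)|\le1$. If $f$ lies in an
ideal of $T$ generated by $S$ heavy polynomials, then $\rho(f)\le Se^{1-L}$.
\end{lemma}

\begin{proof}
Taking components gives an identity $f=\sum_ih_ih_i'$ in $\K[Z]$ with at most
$S$ terms. Here $h_i$ is heavy, $h_i'$ is bihomogeneous, and each product has
the bidegree of $f$. Either $w(h_i)\ge L$, or $w(h_i)\le-L$ and then
$w(h_i')\ge L-1$. In both cases Lemma~\ref{lem:basic}(ii) gives
$\rho(h_ih_i')\le e^{1-L}$. Now use subadditivity.
\end{proof}

\begin{lemma}[Functions of one low-degree element]\label{lem:onestep}
Let $J\geq1$, and let $u\in T$ have degree at most $J$ and no constant term.
There are at most $4d^3$ heavy polynomials modulo which every element of
$\K[u]$ is congruent to a polynomial of degree at most $2\kappa LJ^2$.
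\end{lemma}

\begin{proof}
Write $u=u_++u_-$, where $u_+$ collects the components of positive weight and
$u_-$ those of negative weight. By Lemma~\ref{lem:dio}, every bidegree $\alpha$
that occurs in $u$ satisfies
\begin{equation}\label{eq:slope}
|w(\alpha)|\ge\frac{|\alpha|}{\kappa J^2}.
\end{equation}
Weights of the same sign add without cancellation. So \eqref{eq:slope} also
holds for every bidegree that occurs in a power of $u_+$ or in a power of $u_-$.
In these powers, every component of degree at least $\kappa LJ^2$ is therefore
heavy.

Take all such components of $u_+^t$ and $u_-^t$ for $1\le t\le d$. Higher powers
vanish in $T$. There are at most $2d^2$ nonzero bidegrees of total degree at
most $d$, so we have taken at most $4d^3$ polynomials. Modulo them, every power
of $u_+$ or $u_-$ has degree at most $\kappa LJ^2$. Every element of $\K[u]$ is
a linear combination of products $u_+^tu_-^{t'}$, and the lemma follows.
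\end{proof}

Let $C$ be a rational circuit, and let $\ell$ assign an affine form in $Z$ to
each of its variables. If $C$ is defined at the point $\ell(0)$, then after this
substitution every gate computes a power series in $Z$. Denote the output by
$C(\ell)$.

\begin{proposition}[Rank of a shallow circuit]\label{prop:circuit}
Over any field, let $C$ have size $s$ and multiplicative depth at most $D$, and
let it be defined at $\ell(0)$. If $|w(\beta)|\le1$ and $d=|\beta|\ge2$, then
\[
\rho\bigl(C(\ell)_\beta\bigr)\le8sd^3e^{1-L},
\qquad\text{where}\quad L=\frac{d^{\,4^{-D}}}{2\kappa}.
\]
\end{proposition}

\begin{proof}
We allow every gate to add a constant to its result at no cost.

\emph{A special case.} Assume that $\chr\K=0$ and that every gate value has a
nonzero constant term. Put
\[
B=2\kappa L=d^{\,4^{-D}}>1,\qquad J_\delta=B^{4^\delta-1}.
\]
Then $J_0=1$, $J_{\delta+1}=B(BJ_\delta^2)^2$, and $J_D=d/B<d$.

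We process the gates in topological order, enlarging an ideal $I\subseteq T$
generated by heavy polynomials. We maintain that each processed gate of
multiplicative depth $\delta$ is congruent modulo $I$ to a polynomial of degree
at most $J_\delta$. Congruence modulo $I$ preserves constant terms. Inputs and
sum gates need no new generators.

Consider a product or division gate of multiplicative depth $\delta+1$ with $r$
incoming wires. Write its inputs as $\lambda_i(1+u_i)$, where $\lambda_i\ne0$
and $u_i$ has no constant term. Up to a scalar factor and an added constant, its
value is
\[
\prod_{i=1}^r(1+u_i)^{\pm1}=\exp\Bigl(\sum_{i=1}^r\pm\log(1+u_i)\Bigr).
\]
In $T$, both series are polynomials in their nilpotent arguments, so they
respect congruences. Replace each $u_i$ by a congruent polynomial of degree at
most $J_\delta$, and add to $I$ the generators that Lemma~\ref{lem:onestep}
gives for it. The argument of $\exp$ is now congruent to a polynomial $u$ of
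degree at most $BJ_\delta^2$ with no constant term. Apply the lemma once more,
to $u$. The gate becomes congruent to a polynomial of degree at most
$B(BJ_\delta^2)^2=J_{\delta+1}$.

This gate used the lemma $r+1\le2r$ times. The final ideal therefore has at most
$8sd^3$ heavy generators. It is bigraded, and modulo it the output has degree
less than $d$. Hence $C(\ell)_\beta\in I$, and Lemma~\ref{lem:ideal} applies.

\emph{The general case.} Replace every constant and coefficient in $C$ and
$\ell$ by its own indeterminate. Also add a fresh indeterminate $t_v$ to the
value of each gate $v$, including the input gates. Let $\mathbf t$ list all
these indeterminates. Let $\mathbb Z[\mathbf t]\to\K$ restore the original
constants and send each $t_v$ to $0$. If $\mathfrak p$ is its kernel, this map
extends to the local ring
$O=\mathbb Z[\mathbf t]_{\mathfrak p}\subseteq\mathbb Q(\mathbf t)$.

By induction, each new gate value lies in $O[[Z]]$ and specializes to the old
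one. At a division gate, the constant term of the divisor has nonzero image in
$\K$, so it is a unit of $O$. The constant term of gate $v$ is $t_v$ plus an
expression that does not involve $t_v$, so it is nonzero. The special case thus
applies over $\mathbb Q(\mathbf t)$.

In the monomial bases, the matrices that define the weighted rank of the
$\beta$-component of the new output have entries in $O$. They specialize to the
matrices for $C(\ell)_\beta$. Specialization cannot increase rank, and the
numbers $\pi(\alpha)$ do not depend on the field. So the bound holds over $\K$.
\end{proof}

\subsection{Passing to limits}

From here to the end of Section~\ref{sec:degeneration}, $\K$ is algebraically
closed. Closures are Zariski closures in spaces of polynomials of bounded
degree. We use the following fact without further comment. If a family depends
polynomially on $\eps$ and lies in a closed set for all $\eps\ne0$, then it also
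lies there for $\eps=0$.

\begin{definition}[Degenerations of a pair]
For polynomials $p$ and $q\ne0$, let $\Orb(p,q)$ be the closure of the set of
pairs $(\lambda p(\ell),\mu q(\ell))$, where $\lambda,\mu\in\K$ and $\ell$ ranges
over substitutions of affine forms in $Z$.
\end{definition}

\begin{theorem}[Lower bound from a degeneration]\label{thm:general}
Let $k\ge1$ and $d=\deg G_k$, and suppose that $(G_k,1)\in\Orb(p,q)$. Then every
rational circuit of multiplicative depth at most $D$ for $p/q$ has size at least
\[
\frac{1}{200d^3}\exp\Bigl(\frac{d^{\,4^{-D}}}{2\kappa}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $C$ be such a circuit, of size $s$. Let $\beta$ be the bidegree of $G_k$, and
let $L$ be as in Proposition~\ref{prop:circuit}. Consider the triples
$(\lambda,\mu,\ell)$ for which $C$ is defined at $\ell(0)$ and
$\mu q(\ell(0))\ne0$. They form a dense subset of the affine space of all
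triples. The corresponding pairs $(u,v)=(\lambda p(\ell),\mu q(\ell))$ are
therefore dense in $\Orb(p,q)$. For each of them, $u/v=(\lambda/\mu)C(\ell)$, so
\[
\rho\bigl((u/v)_\beta\bigr)\le8sd^3e^{1-L}.
\]
The map $(u,v)\mapsto(u/v)_\beta$ is regular on the open set where $v(0)\ne0$.
By Lemma~\ref{lem:basic}(iv), the inequality extends to every pair of
$\Orb(p,q)$ in that open set, including $(G_k,1)$.
Proposition~\ref{prop:hard} now gives $1/8\le8sd^3e^{1-L}$. Finally, $64e<200$.
\end{proof}

\section{An explicit formula--Hankel degeneration}\label{sec:degeneration}

\subsection{From the formula to a continuant}

Call a matrix \emph{elementary} if it has the form
$E(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ or
$E(u)^{\mathsf T}$, where $u$ is an affine form in $Z$. Let $\mathcal E_t$ be the
closure of the set of products of $t$ elementary matrices. These sets increase
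with $t$ and are stable under transposition. Continuity of multiplication gives
$\mathcal E_t\mathcal E_{t'}\subseteq\mathcal E_{t+t'}$. For a polynomial $f$,
let $\cost(f)$ be the least $t\ge1$ such that $E(\lambda f)\in\mathcal E_t$ for
all $\lambda\in\K$. Affine forms have cost $1$. The following rules are a form
of the gadgets in \cite{BIZ}.

\begin{lemma}[Cost rules]\label{lem:cost}
In every characteristic,
\[
\cost(f+g)\le\cost(f)+\cost(g),\qquad\cost(f^2g)\le2\cost(f)+\cost(g).
\]
If $\chr\K\ne2$, then also $\cost(fg)\le8\cost(f)+2\cost(g)$.
\end{lemma}

\begin{proof}
The first rule follows from $E(u)E(v)=E(u+v)$. For the second, set $\eps=0$ on
the right side of
\[
E(f/\eps)\,E(-\lambda\eps^2g)^{\mathsf T}\,E(-f/\eps)=
\begin{pmatrix}
1-\lambda\eps fg&\lambda f^2g\\
-\lambda\eps^2g&1+\lambda\eps fg
\end{pmatrix}.
\]
The third follows from $4fg=(f+1)^2g-(f-1)^2g$ and
$\cost(f\pm1)\le2\cost(f)$.
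\end{proof}

\begin{lemma}[Cost of the hard polynomial]\label{lem:costG}
Let $k\ge1$. Suppose either that $\chr\K\ne2$, $b=2$, and $P=1$, or that
$\chr\K=2$ and $P=2^k$. Then $\cost(G_k)\le2^{6bk}$.
\end{lemma}

\begin{proof}
In the first case, a product of three polynomials of cost at most $c$ has cost
at most $8c+2(8c+2c)=28c$. Each step of the recursion multiplies the cost bound
by at most $128\cdot28<2^{12}$.

In the second case $G_k=F_k^{2^k}$, because $F_k$ has coefficients in $\F_2$.
Put $M=2\cdot8^b(2b+1)$ and $j_+=\max\{j,0\}$. We claim that
\[
\cost\bigl(F_j^{2^t}\bigr)\le3^tM^{j_+}\qquad\text{for }j\ge-1\text{ and }t\ge j_+.
\]
For $j\le0$, this follows from $\cost(h^2)\le2\cost(h)+1\le3\cost(h)$. For
$j\geq0$ and $t\ge j+1$, the Frobenius map gives
\[
F_{j+1}^{2^t}=\sum_{i=1}^{2\cdot8^b}\bigl(F_{j-1}^{(i)}\bigr)^{2^t}
\prod_{r=1}^b\Bigl(\bigl(F_j^{(i,r)}\bigr)^{2^{t-1}}\Bigr)^2 .
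\]
Applying the rule for $f^2g$ a total of $b$ times bounds the cost of each summand
by $(2b+1)3^tM^j$. This proves the claim. Now take $j=t=k$, and note that
$3M=6(2b+1)8^b\le2^{6b}$ for $b\ge2$.
\end{proof}

\begin{lemma}[Continuant pairs]\label{lem:continuant}
If $n\ge2\cost(f)+1$, then $(f,1)\in\Orb(K_n,K_{n-1})$.
\end{lemma}

\begin{proof}
Put $N(u)=\left(\begin{smallmatrix}u&1\\1&0\end{smallmatrix}\right)$. The first
column of $N(x_n)\cdots N(x_1)$ is $(K_n,K_{n-1})^{\mathsf T}$. We have
$E(u)=N(u)N(0)$ and $E(u)^{\mathsf T}=N(0)N(u)$. So for every $t\ge\cost(f)$,
the matrix $E(f)$ lies in the closure of the products of $2t$ matrices $N(u)$
with affine $u$.

Multiply on the right by $N(0)$ if $n=2t+1$, and by $N(-1)N(1)$ if $n=2t+2$.
Both multipliers have first column $(0,1)^{\mathsf T}$. The resulting matrix has
first column $(f,1)^{\mathsf T}$.
\end{proof}

\subsection{From continuants to Hankel determinants}

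The next lemma applies Ferman's quadratic weights \cite[Theorem~4.1]{Ferman} to
two consecutive minors at once.

\begin{lemma}[Hankel pairs]\label{lem:hankelpair}
For $n\geq2$, we have $\Orb(K_n,K_{n-1})\subseteq\Orb(\Delta_n,\Delta_{n-1})$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_n$ be affine forms, and choose $\iota\in\K$ with
$\iota^2=-1$. Put $u_{2i}=\ell_{i+1}$ and $u_{2i+1}=\iota$, and substitute
$a_r=u_r\eps^{-\lceil r^2/2\rceil}$. Multiply row $i$ of the Hankel matrix by
$\eps^{i^2}$ and column $j$ by $\eps^{j^2}$. This multiplies each leading
principal minor by a scalar. The entry in position $(i,j)$ becomes
\[
u_{i+j}\,\eps^{\lfloor(i-j)^2/2\rfloor}.
\]
At $\eps=0$ the matrix is tridiagonal, with diagonal $\ell_1,\dots,\ell_n$ and
with $\iota$ on the two adjacent diagonals. Its leading principal minors satisfy
the continuant recurrence, so the last two are $K_{n-1}(\ell)$ and $K_n(\ell)$.
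Rescaling the two coordinates and taking closures finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hankel}]
Regard the circuit as one over the algebraic closure $\K$ of $\F$. Take $b=2$ if
$\chr\F\ne2$, and $b=4^{4^D}$ otherwise. If $n\le2^{6b+1}$, then $\Lambda<1$ and
the claimed bound is less than $1$. Otherwise let $k\ge1$ be the largest integer
with $2^{6bk+1}+1\le n$. Then $n\le2^{6b(k+1)+1}$, so
\[
2^k\ge\tfrac13n^{1/(6b)}.
\]
Choose $P$ as in Lemma~\ref{lem:costG}. By
Lemmas~\ref{lem:costG}--\ref{lem:hankelpair}, the pair $(G_k,1)$ lies in
$\Orb(K_n,K_{n-1})$ and in $\Orb(\Delta_n,\Delta_{n-1})$. Applying the map
$(u,v)\mapsto(u,1)$ shows that it also lies in $\Orb(K_n,1)$ and in
$\Orb(\Delta_n,1)$. In particular, $d=\deg G_k\le n$.

Theorem~\ref{thm:general} therefore applies to all three functions, and it
remains to estimate $L=d^{\,4^{-D}}/(2\kappa)$. If $\chr\F\ne2$, then $\kappa=3$
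and $d\ge2^k$, so
\[
L\ge\frac{n^{4^{-D}/12}}{6\cdot3^{1/4}}\ge\Lambda .
\]
If $\chr\F=2$, then $\kappa=(b+1)2^k$ and $d^{\,4^{-D}}\ge b^{k4^{-D}}=4^k$.
Hence $L\ge2^k/(2b+2)\ge\Lambda$.
\end{proof}

\section{Hankel determinants and normal Euclidean sequences}\label{sec:normal}

Let $f$ and $g$ be monic of degrees $m$ and $m-1$, and write
\[
\frac gf=\sum_{i\ge0}a_ix^{-i-1},\qquad a_0=1.
\]
In this section the $\Delta_i$ are evaluated at these coefficients. The remainder
sequence is \emph{normal through $R_i$} if $\deg R_j=m-j$ for all $j\le i$. Put
$c_j=[x^{m-j}]R_j$. The following identity is classical. We include a proof that
works over every field.

\begin{lemma}[Consecutive Hankel minors]\label{lem:minors}
If $1\le i\le m$ and the sequence is normal through $R_{i-1}$, then
\[
\Delta_i=(-1)^{i-1}c_i\,c_{i-1}\,\Delta_{i-1}.
\]
\end{lemma}

\begin{proof}
The B\'ezout coefficients satisfy $V_0=0$, $V_1=1$, and
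$V_{j+1}=V_{j-1}-Q_jV_j$. For $1\le j<i$, the quotient $Q_j$ is linear with
leading coefficient $c_{j-1}/c_j$. Hence $V_i=\sum_{t<i}v_tx^t$ with
$v_{i-1}=(-1)^{i-1}/c_{i-1}$.

Since $\deg R_i\le m-i$, we have
\[
U_i+V_i\,\frac gf=\frac{R_i}{f}=c_ix^{-i}+\text{lower powers of }x.
\]
Comparing the coefficients of $x^{-1},\dots,x^{-i}$ gives
\[
(a_{r+t})_{0\le r,t<i}\,(v_0,\dots,v_{i-1})^{\mathsf T}=(0,\dots,0,c_i)^{\mathsf T}.
\]
Multiply by the adjugate matrix. The last coordinate reads
$\Delta_iv_{i-1}=\Delta_{i-1}c_i$, which is the claim.
\end{proof}

\begin{corollary}[Normality and the middle coefficient]\label{cor:normal}
Let $1\le n\le m$. The sequence is normal through $R_n$ if and only if
$\Delta_1\cdots\Delta_n\ne0$. In that case $c_n=\Delta_nh_n$, where $h_n$ is, up
to sign, a fixed product of integer powers of $\Delta_1,\dots,\Delta_{n-1}$. In
particular, $h_n$ does not involve $a_{2n-2}$.
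\end{corollary}

\begin{proof}
A sequence that is normal through $R_{i-1}$ is normal through $R_i$ exactly when
$c_i\ne0$. Both assertions now follow from Lemma~\ref{lem:minors} by induction.
\end{proof}

\section{From one Euclidean coefficient to a Hankel ratio}\label{sec:reduction}

Let $\widetilde\Delta_i$ denote the polynomial $\Delta_i$ with $a_0=1$. It is
nonzero over every field, because $\Delta_i$ is homogeneous and contains the
monomial $\pm a_{i-1}^i$.

\begin{lemma}[Removing a cofactor]\label{lem:cofactor}
Let $\F$ be infinite and $n\ge2$. Let $h\in\F(a_1,\dots,a_{2n-1})$ be nonzero and
free of $a_{2n-2}$. Suppose that $\widetilde\Delta_nh$ has a rational circuit of
size $s$ and multiplicative depth at most $D$. Then $\Delta_n/\Delta_{n-1}$ has
one of size $O(s+n)$ and multiplicative depth at most $D+3$.
\end{lemma}

\begin{proof}
Put $u=\widetilde\Delta_nh$, and obtain $u'$ from $u$ by replacing $a_{2n-2}$
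with $a_{2n-2}+1$. This variable occurs only in the last diagonal entry of the
Hankel matrix. Hence $u'-u=\widetilde\Delta_{n-1}h\ne0$, and
\[
\frac{u}{u'-u}=\frac{\widetilde\Delta_n}{\widetilde\Delta_{n-1}}.
\]
Substitute $a_i/a_0$ for each $a_i$ and multiply the result by $a_0$. By
homogeneity this gives $\Delta_n/\Delta_{n-1}$.

We have used two parallel copies of the circuit and three further multiplicative
layers. Both substitutions are injective maps of function fields, so all
divisors remain nonzero. The output does not depend on $a_{2n-1}$. Since $\F$ is
infinite, we can fix that variable to a constant that keeps all divisors nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
By Lemma~\ref{lem:generic}, there is a rational circuit of size at most $s$ and
multiplicative depth at most $D$ that is defined and outputs $[x^n]R_n$ on a
nonempty open set of pairs. Fix $f=x^{2n}+f_1x^{2n-1}+\dots+f_{2n}$ to be the
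first member of one such pair. The circuit remains defined and correct on a
nonempty open set of polynomials $g=x^{2n-1}+g_1x^{2n-2}+\dots+g_{2n-1}$.

The expansion of $g/f$ gives
\[
g_j=a_j+f_1a_{j-1}+\dots+f_{j-1}a_1+f_j\qquad(1\le j\le2n-1).
\]
This is an invertible affine change of variables. It costs $O(n^2)$ wires and no
multiplicative depth. By Corollary~\ref{cor:normal}, the resulting circuit agrees
with $\widetilde\Delta_nh_n$ on a nonempty open set, and hence computes that
rational function. Apply Lemma~\ref{lem:cofactor}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi_n$ have size $s$ and multiplicative depth at most $D$.
Theorems~\ref{thm:reduction} and~\ref{thm:hankel} give
\[
\ln(s+n^2)\ge\Lambda-O(\log n),
\]
where $\Lambda$ is taken at depth $D+3$ and the implied constant is absolute.

If $\chr\F\ne2$, then $\Lambda=\frac18n^{4^{-D}/768}$. Since $768<4^5$, part (i)
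follows. If $s$ is polynomial in $n$, then $\Lambda=O(\log n)$. This forces
$4^D=\Omega(\log n/\log\log n)$, which proves (ii).

If $\chr\F=2$, then $\Lambda=n^{1/(6b)}/(6b+6)$ with $b=4^{4^{D+3}}$. Part (i)
follows because $1/(6b)>b^{-4}=\eta_D$.

A circuit for either complete scheme has $[x^n]R_n$ among its outputs, so it
obeys the same bounds.
\end{proof}

\begin{remark}[An upper bound]\label{rem:upper}
An $n\times n$ determinant is an entry of a product of $O(n)$ matrices of
polynomial dimension with affine entries \cite{MV}. Multiplying them in blocks of
length $O(n^{1/D})$ gives multiplicative depth $D$ and size $n^{O(n^{1/D})}$. The
coefficients $a_i$ come from polynomial division, which has constant-depth
circuits of polynomial size (see \cite{AW}). By Corollary~\ref{cor:normal}, size
$\exp(n^{O(1/D)})$ therefore suffices for the task in Theorem~\ref{thm:main} when
$D$ is a large enough constant.
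\end{remark}

\section{Further consequences}\label{sec:consequences}

\subsection{Continued fractions, subresultants, and Pad\'e approximation}

Ferman also proves superpolynomial bounds for the quotient sequence, for the
principal subresultant coefficients, and for Pad\'e denominators. Each of these
bounds becomes exponential, already for one output coordinate.

\begin{theorem}[Other Euclidean outputs]\label{thm:other}
Let $\F$ be infinite. For each constant $D$ there is $\eta>0$ such that, for all
large $n$, a piecewise circuit of multiplicative depth at most $D$ needs size
$\exp(n^\eta)$ to output any one of the following on a nonempty open set:
\begin{enumerate}[label=(\roman*)]
\item the coefficient $[x]Q_n$, for monic pairs of degrees $(2n,2n-1)$;
\item the principal subresultant coefficient of index $n$ of such a pair;
\item the coefficient $q_1$ in the denominator $1+q_1z+\dots+q_nz^n$ of the
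$[n-1/n]$ Pad\'e approximant to $\sum_{i<2n}a_iz^i$.
\end{enumerate}
\end{theorem}

\begin{proof}
On sequences that are normal through $R_n$, the reciprocal of $[x]Q_n$ is
$c_n/c_{n-1}$. The subresultant coefficient is $\pm c_n\prod_{i<n}c_i^2$, by
\cite[Proposition~5.4]{Ferman}, whose proof by row operations is valid over any
field. By Corollary~\ref{cor:normal}, both have the form $\widetilde\Delta_nh$
with $h$ nonzero and free of $a_{2n-2}$. The proof of
Theorem~\ref{thm:reduction} therefore applies to (i) and (ii), with at most one
extra division.

In (iii), the denominator is generically the unique solution of
\[
(a_{r+t})_{0\le r,t<n}\,(q_n,\dots,q_1)^{\mathsf T}=-(a_n,\dots,a_{2n-1})^{\mathsf T}.
\]
Increasing $a_{2n-1}$ by $1$ thus changes $q_1$ by $-\Delta_{n-1}/\Delta_n$.
After Lemma~\ref{lem:generic}, two copies of the circuit and one division compute
$\Delta_n/\Delta_{n-1}$. In all three cases Theorem~\ref{thm:hankel} finishes the
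proof.
\end{proof}

\subsection{The number of division steps}

A monic pair of degrees $(2n,2n-1)$ takes the maximum number of division steps
exactly when its sequence is normal through $R_{2n}$. Call such a pair
\emph{normal}. To show that this single bit is hard, we use the following theorem
of Bhattacharjee et al.\ \cite{Factor}. In characteristic zero, suppose that a
nonzero $N$-variate polynomial of degree $d$ has a division-free circuit of size
$s$ and depth $D$. Then each of its factors has a circuit, over the algebraic
closure, of size $\operatorname{poly}(s,d,N)$ and depth $D+O(1)$.

\begin{theorem}[Testing normality]\label{thm:decision}
Let $\chr\F=0$. For each constant $D$ there is $\eta>0$ such that the following
holds for all large $n$. A piecewise circuit of depth at most $D$ that outputs $1$
on normal pairs of degrees $(2n,2n-1)$, and $0$ on all other monic pairs of those
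degrees, has size at least $\exp(n^\eta)$.
\end{theorem}

\begin{proof}
Let the circuit have size $s$, and fix $f=x^{2n}$. Then $a_1,\dots,a_{2n-1}$ are
the coefficients of $g$, and all later $a_i$ vanish. For $i\le2n$, the monomial
$\pm a_{i-1}^i$ shows that $\widetilde\Delta_i$ remains nonzero. By
Corollary~\ref{cor:normal}, the normal pairs form a nonempty open set. So the
rational circuit given by Lemma~\ref{lem:generic} computes the constant $1$.

Represent each of its gates by a numerator and a denominator, using the usual
rules for fractions. Let $\Pi$ be the product of all the nonzero polynomials so
obtained. Then $\Pi$ has a division-free circuit of size $O(s^2)$ and depth
$O(D)$, and its degree is at most $s^{O(D)}$. At any point where $\Pi\ne0$,
Lemma~\ref{lem:generic} shows that the piecewise circuit outputs $1$. The pair is
then normal, so $\widetilde\Delta_n\ne0$ there.

Write $\widetilde\Delta_n=\widetilde\Delta_{n-1}\cdot(a_{2n-2}-\psi)$, where
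$\psi$ is a rational function of $a_1,\dots,a_{2n-3}$. We have shown that $\Pi$
vanishes at $a_{2n-2}=\psi$ whenever $\widetilde\Delta_{n-1}\ne0$. Hence it
vanishes identically under this substitution. By Gauss's lemma, $\Pi$ has a
polynomial factor $\widetilde\Delta_nh$, where $h$ is a nonzero rational function
free of $a_{2n-2}$.

By the quoted theorem, this factor has a circuit of depth $O(D)$ and size
$(sn)^{O(D)}$. Apply Lemma~\ref{lem:cofactor} over the algebraic closure, and then
Theorem~\ref{thm:hankel}.
\end{proof}

\paragraph{Determinants and matrix products.}
The polynomial $\Delta_n$ is an affine projection of the generic $n\times n$
determinant, and $K_n$ is an affine projection of an entry of a product of $n$
generic $2\times2$ matrices. If $p$ is an affine projection of $p'$, then
$\Orb(p,1)\subseteq\Orb(p',1)$. The bounds of Theorem~\ref{thm:hankel} therefore
hold for both of these families, over every field.

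\section{Conclusion}

In constant depth, the greatest common divisor has circuits of polynomial size,
while one coefficient of the middle remainder needs size $\exp(n^{\Omega(1)})$.
The lower bound comes from a weighted rank that is large for a read-once formula,
small for shallow circuits, and well behaved under limits.

Three questions remain open. Outside characteristic two, the optimal exponent at
depth $D$ lies between $4^{-D-5}$ and $O(1/D)$, and we do not know where. In
characteristic two our exponent is much smaller, because the continuant gadgets
produce only a Frobenius power of the formula. Finally, our reduction uses generic
inputs. It says nothing about piecewise circuits that are required to be correct
only at the points of a fixed finite field.

\end{document}
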